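# The envelope of meromorphy of a symplectic surface with positive Chern number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ivashkovich and Shevchishin showed that the envelope of meromorphy of a symplectic sphere with positive Chern number in a disk-convex Kähler surface X contains a rational curve. We treat surfaces of every genus and determine the envelope. Unless the surface is an embedded sphere of square −1 or 0, X is projective and the envelope is all of X.

## 1. Introduction

Throughout, X is a connected complex surface and ω is a symplectic form taming its complex structure, for example a Kähler form. Real surfaces are smooth, closed and connected. A symplectic surface M is *positively immersed* if its only singularities are transverse positive double points. Write c₁(M) = c₁(X)·[M] and M² = [M]·[M]. If M has genus g and δ double points, then

$$M^2=c_1(M)+2g-2+2\delta. \tag{1}$$

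Call a sequence of holomorphic maps uₙ: Σₙ → X *controlled* if:

- the Σₙ are compact connected Riemann surfaces with nonempty boundary, all of one topological type;
- the areas ∫uₙ\*ω are bounded;
- there is a fixed finite union A of annuli, identified holomorphically with a collar of each ∂Σₙ, on which the uₙ converge smoothly.

We call X *disk-convex* if every controlled sequence has a subsequence whose images lie in one compact set. This follows from the definition in [IS1, 5.1.1]. It holds for compact surfaces and for holomorphically convex ones.

Riemann domains π: Ω → X are connected and unramified, and areas in Ω are measured with π\*ω. The *envelope of meromorphy* of a domain U ⊂ X is the largest Riemann domain containing U to which all meromorphic functions on U extend.

### Previous results

Let M be a positively immersed symplectic sphere in a Kähler surface X.

- Theorem 1 of [IS1] assumes that c₁(M) > δ and that X has no pseudoholomorphic spheres of negative square. It states that the envelope of any neighbourhood of M is unbounded or contains a rational curve. Higher genus is treated only in ℂP², up to degree 8.
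- The strongest general theorem I know is the main theorem of [IS2]; see also [IS3]. If X is disk-convex and c₁(M) > 0, the envelope contains a rational curve C with c₁(C) > 0. This still concerns only spheres. It also allows C to be an exceptional curve, so it does not determine the envelope.
- Nemirovski [N] used the Seiberg–Witten adjunction inequality for Stein surfaces. His method allows any genus and does not require a symplectic surface. To determine the envelope it needs a solution of the Levi problem over X, and in particular it gives Theorem 1 below for ℂP². The Levi problem over Hirzebruch surfaces is solved in [IMS]. I know of no solution over general rational or ruled surfaces.

### New results

**Theorem 1.** *Let X be disk-convex, and let M ⊂ X be a positively immersed symplectic surface of any genus with c₁(M) > 0. Suppose that M is not an embedded sphere of square −1 or 0. Then X is a compact, projective, birationally ruled surface. Every meromorphic function on a connected neighbourhood U of M extends to a rational function on X. Thus the envelope of meromorphy of U is X.*

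This removes the genus restriction, and the conclusion is stronger even for spheres. The conclusion fails for the two excluded kinds of sphere, and it fails if c₁(M) = 0 is allowed (§6). Nothing is claimed here for those spheres or for non-symplectic surfaces.

**Corollary.** *In Theorem 1, every injective holomorphic map from U to a smooth projective surface X′ extends to a birational map X ⇢ X′.*

Theorem 1 follows from a result on the Levi problem. A Riemann domain is *locally Stein* if every point of X has a neighbourhood whose preimage is Stein.

**Theorem 2.** *Let π: Ω → X be a locally Stein Riemann domain over a disk-convex X. Suppose that Ω contains an embedded π\*ω-symplectic surface M with c₁(M) > 0 and M² > 0. Then Ω = W∖R, where W is a smooth projective birationally ruled surface and R is a possibly empty curve with negative definite intersection matrix. The map π extends holomorphically to W.*

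The main step is purely symplectic. Let (W,σ) be a connected symplectic 4-manifold without boundary, with a tame almost complex structure J₀. Call J *allowed* if it is σ-tame and equals J₀ outside a compact set. Consider the following condition.

**(C)** For every allowed J, every β ∈ H₂(W;ℤ) and every compact K ⊂ W, the closed connected embedded J-curves of class β that meet K all lie in one compact set.

**Theorem 3.** *If (C) holds and W contains an embedded symplectic surface M with c₁(M) > 0 and M² > 0, then W is compact.*

**Sources of the ideas.** Changing the almost complex structure near M and applying a continuity principle elsewhere is the idea of [IS1]. The filling of a 4-manifold by a pencil of spheres is due to Gromov [Gro] and McDuff [M1]. In higher genus we replace the pencil by a family cut out by a smooth section of the Abel–Jacobi map. This was suggested by the Ozsváth–Szabó relation between Seiberg–Witten invariants [OS].

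We cannot use the disk-convexity of envelopes stated in [IS1, Theorem 5.1.3], because it can fail through ramification (§6). Sections 3 and 4 adapt the argument of [IS1] to prove a substitute.

## 2. Proof of Theorem 3

We use the following standard facts about closed curves for a smooth tame J. General references are [MS2, We].

**(J1)** Distinct irreducible J-curves intersect positively. An irreducible J-curve C of geometric genus h satisfies C² − c₁(C) ≥ 2h − 2, with equality exactly when it is embedded [M2, MW].

**(J2)** An irreducible J-curve is homologous, within any neighbourhood, to a connected embedded symplectic surface. The same holds for a connected union of symplectic surfaces having only transverse positive double points ([M2]; [Go, §2]).

**(J3)** Let 𝒰 be open and relatively compact. After a generic perturbation of J in 𝒰, the simple curves of class β and genus h that meet 𝒰 form a manifold of dimension 2(c₁(β) + h − 1), for all β and h. For embedded curves with c₁ > 0, the same holds for every J, without the condition of meeting 𝒰 [Gro, HLS].

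**(J4)** A sequence of J-curves of fixed genus and bounded area in a compact set has a subsequence converging to a stable map.

We also use a *linear model*. Let S be an embedded symplectic surface. Give it a complex structure, and let L → S be a holomorphic line bundle of degree S². There is an allowed J for which a neighbourhood of S is biholomorphic to a neighbourhood of the zero section of L. Indeed, identify L with the symplectic normal bundle. The resulting complex structure is tame along S, hence near S. It can be patched to J₀ because the space of tame linear complex structures is contractible.

### Step 1. A minimal surface

Call an embedded symplectic surface S *good* if c₁(S) ≥ 2 and S·T ≠ 0 for some T ∈ H₂(W;ℤ).

Good surfaces exist. Take the linear model of M with L = 𝒪(D), where D consists of M² > 0 distinct points. The graph of a small section with divisor D meets M transversally and positively. By (J2), the union is homologous to a connected embedded symplectic surface. Its class is 2[M], so it is good.

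By (1), good surfaces have nonnegative square. Choose a good S whose square n is smallest. Let g be its genus, and put c = c₁(S) and d = c + g − 1. Then

$$n=c+2g-2\ge 2g,\qquad d=n-g+1\ge g+1. \tag{2}$$

Choose an allowed J that is a linear model on a closed disc bundle P ⊂ L around S. Perturb it as in (J3) on 𝒰 = P′∖P, where P′ is a relatively compact open neighbourhood of P.

Let ℳ be the space of connected embedded J-curves homologous to S. They have genus g, and ℳ is a manifold of dimension 2d. All of them meet a fixed cycle representing T. By (C), they lie in one compact set N. We shall prove that N = W.

### Step 2. Degenerations

By (J4), every sequence in ℳ has a subsequence converging to a stable map. Write its image cycle as Z = Σ mᵢCᵢ, with the Cᵢ distinct and irreducible. This cycle is connected and homologous to S. The geometric genera gᵢ of the Cᵢ satisfy Σgᵢ ≤ g.

If Z ∈ ℳ, the subsequence converges in ℳ. Indeed, one component of the stable map is then an isomorphism onto Z and has genus g. Any other components would form trees of constant spheres, which stability forbids. If Z ∉ ℳ, call Z *degenerate*.

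**Claim.** *No degenerate cycle has a component inside P. The degenerate cycles are covered by countably many smooth families of dimension at most 2d − 2.*

Here a family is a product of moduli spaces from (J3) and of single curves, with fixed multiplicities.

*Proof.* A component inside P is homologous to kS, with k ≥ 1 because its area is positive. Comparing areas, k = 1 and this component is all of Z. It is then the graph of a holomorphic section of L, so Z ∈ ℳ. This proves the first assertion. In particular, any component of a degenerate Z that meets S also meets 𝒰, so (J3) applies to it.

Suppose first that Z is irreducible of multiplicity one. It is not embedded, so its genus h is less than g. Then n ≥ 2g > 0, so Z meets S. It belongs to a moduli space of dimension 2(c + h − 1) ≤ 2d − 2.

Now suppose that Z is reducible or multiple. Let C = Cᵢ be a component, of multiplicity m. We have

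$$C\cdot S=mC^2+C\cdot(Z-mC). \tag{3}$$

The last term is positive if Z is reducible, and zero otherwise.

*Case 1: C misses S.* If Z = mC with m ≥ 2, then C² = n = 0. Hence c = 2 and c₁(C) = 1, contradicting C² ≡ c₁(C) mod 2. So Z is reducible, and (3) gives C² < 0. By (J1), each homology class contains at most one such curve. There are therefore only countably many possibilities for C.

*Case 2: C meets S.* Then C·S > 0, and

$$n\ \ge\ m\,C\cdot S\ =\ m^2C^2+m\,C\cdot(Z-mC).$$

In particular n > 0. If C² ≥ n, this inequality forces m = 1 and Z = C, which we have excluded. Thus C² < n.

If c₁(C) ≥ 2, then (J2) would give a good surface of square less than n. Hence c₁(C) ≤ 1, and C belongs to a moduli space of dimension at most 2gᵢ.

Together, the two cases place Z in one of countably many families of dimension at most 2Σgᵢ ≤ 2g ≤ 2d − 2. ∎

### Step 3. A substitute for a pencil

A J-holomorphic cycle Z of class [S] not containing S cuts out an effective divisor

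$$e(Z)=Z\cap S\in\operatorname{Sym}^nS.$$

For n = 0 the symmetric product is a point.

The map e is smooth on ℳ∖{S} and on the families in the Claim. It is also continuous under convergence to a degenerate cycle. To see both facts, take local holomorphic coordinates (z,w) in P with S = {w = 0}. The power sums of the z-coordinates of the intersection points are contour integrals (2πi)⁻¹∮zᵏ dw/w on the curve. These power sums are local coordinates on the symmetric product.

Fix p ∈ S. Since n ≥ 2g, Riemann–Roch shows that every line bundle of degree n on S has a d-dimensional space of sections, and that the sections vanishing at p form a hyperplane. So the Abel–Jacobi map

$$\operatorname{Sym}^n(S\setminus\{p\})\longrightarrow \operatorname{Pic}^n(S)$$

is a bundle of complex affine spaces of dimension d − 1. It therefore has a smooth section. The image Q of that section is a compact submanifold of SymⁿS of real codimension 2d − 2.

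By Sard's theorem, after moving Q by a C¹-small diffeomorphism, we may assume that e is transverse to Q on ℳ∖{S} and on each family in the Claim. The moved Q is still the image of a section of the same affine bundle. Consequently:

(∗) Only countably many degenerate cycles satisfy e(Z) ∈ Q, and none of them passes through p.

Put

$$\mathcal P=\{S\}\cup\{C\in\mathcal M\setminus\{S\}: e(C)\in Q\}.$$

This set is closed in ℳ. Away from S it is a 2-manifold, by transversality.

Near S, the space ℳ consists of the graphs of small sections s ∈ H⁰(S,L), and e sends the graph of s ≠ 0 to div s. The submanifold Q meets the linear system |L| in exactly one divisor, div s₀, and s₀(p) ≠ 0. Thus near S the set 𝒫 consists of the graphs of λs₀, for small λ ∈ ℂ. So 𝒫 is a 2-manifold everywhere.

### Step 4. The degree

Consider the 4-manifold 𝒳 = {(C,x) : C ∈ 𝒫, x ∈ C} and the map ev: 𝒳 → W given by ev(C,x) = x.

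No divisor in Q contains p, so ev⁻¹(p) = {(S,p)}. Near this point ev has the form (λ,z) ↦ (z, λs₀(z)). It is a local diffeomorphism there, because s₀(p) ≠ 0.

Let Λ be the set of limits of ev(ξₖ), over sequences ξₖ leaving every compact subset of 𝒳. It is closed. By Step 2 and the continuity of e, it lies in the union of the cycles in (∗). Hence p ∉ Λ. Since Λ lies in a countable union of smooth images of surfaces, W∖Λ is connected and dense.

Over W∖Λ the map ev is proper. Its degree mod 2, computed at p, is 1. Thus W∖Λ ⊂ ev(𝒳) ⊂ N. Taking closures gives W = N. ∎

## 3. Completing a Riemann domain

In §§3–4, π: Ω → X is a locally Stein Riemann domain and X is disk-convex. We write x → ∞ when x leaves every compact subset of Ω.

A *puncture* is an end of Ω with a neighbourhood biholomorphic to Y₀∖{y}, where Y₀ is a normal surface, y corresponds to the end, and π extends to a meromorphic map Y₀ ⇢ X. By normality, the end determines the germ (Y₀,y).

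Distinct ends have disjoint neighbourhoods. Adding one point for each puncture therefore gives a Hausdorff normal surface Y ⊃ Ω. The set Y∖Ω is closed, discrete and countable.

**Lemma 4.** *Let (T,0) be a normal surface germ, and let φ: T∖{0} → Ω be holomorphic. Suppose that φ(z) → ∞ as z → 0, and that π∘φ is meromorphic on T. Then φ extends continuously to a map T → Y.*

*Proof.* Take a small representative T ⊂ ℂʳ, with φ defined up to its compact boundary ∂T. Then φ is proper on T̄∖{0}.

By normality, 0 has arbitrarily small connected punctured neighbourhoods. Their images lie in one component O of Ω∖φ(∂T). The map φ⁻¹(O) → O is proper. Its fibres are compact analytic subsets of ℂʳ, so they are finite. It is therefore a branched covering, of some degree k.

Sending x ∈ O to its fibre, counted with multiplicity, defines an injective holomorphic map Φ: O → Symᵏ(ℂʳ). Embed the target in an affine space, with k·[0] at the origin. For x ∈ O, properness of φ shows that Φ(x) → 0 if and only if x → ∞.

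Let G be a small ball about the origin. Then Φ⁻¹(G) avoids a neighbourhood of the compact set φ(∂T), which contains ∂O. It follows that Φ: Φ⁻¹(G) → G∖{0} is proper. By the theorems of Remmert and Remmert–Stein, the closure of its image is an analytic surface in G. The normalization of that surface is Φ⁻¹(G) with finitely many points added, each corresponding to an end of Ω.

By connectedness, φ(z) tends to one of these points, y, as z → 0. The extension of φ is a finite surjective map of normal germs. The closure of the graph of π near y is the image of the graph of π∘φ under the finite map φ × id. So π is meromorphic at y, and y is a puncture. ∎

At each added point y, resolve both Y and the indeterminacy of π, blowing up at least once. We obtain a smooth complex surface W with a proper map W → Y and a holomorphic map π: W → X. The complement W∖Ω is a locally finite disjoint union of compact curves R_y. Each R_y has negative definite intersection matrix.

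**Lemma 5.** *Given a compact set M ⊂ Ω, there is a symplectic form σ on W that tames the complex structure and equals π\*ω near M.*

*Proof.* For each y there is a divisor D supported on R_y such that 𝒪(−D) has a metric of positive curvature near R_y [Gra]. This bundle is trivial off R_y, so the metric can be made flat outside a small neighbourhood of R_y. Let η_y be its curvature form. Choose the supports of the η_y to be compact, disjoint, locally finite and disjoint from M.

The form π\*ω is nonnegative on all complex tangent lines of W, and positive on those of Ω. So σ = π\*ω + Σε_yη_y works for sufficiently small ε_y > 0. ∎

## 4. The continuity principle

We use two results on curves with boundary. Let vₙ: Σₙ → X be a controlled sequence with images in a compact set.

**(G) Compactness** ([IS4]; also stated in [IS1, §6.3]). A subsequence converges to a stable holomorphic map v: Σ → X, where Σ is a compact connected nodal curve with boundary. In particular, there are maps κₙ: Σₙ → Σ that collapse disjoint circles to the nodes and are diffeomorphisms elsewhere, with dist(vₙ, v∘κₙ) → 0 uniformly. Away from the nodes, the maps and complex structures converge smoothly. The collars converge to a collar A of ∂Σ.

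**(F) Joining by a family** ([IS2, Theorem 3.4] with [Ra]; see [IS1, Proposition 5.1.1]). For such a convergent sequence, after narrowing the collars, there exist an index n, a connected Riemann surface B, a holomorphic family 𝒞 → B of connected nodal curves with boundary, and a holomorphic map V: 𝒞 → X with these properties:

- two of the fibres, over points b₁ and b₀, are (Σₙ,vₙ) and (Σ,v);
- the family has a holomorphically trivial collar A × B.

The family can be chosen in an arbitrarily small neighbourhood of (Σ,v), with n arbitrarily large. Thus V on A × B is as close as desired to v on A, and the collar over b₁ is as close as desired to the given collar of Σₙ.

We also need a form of Hartogs' theorem for lifts.

**Lemma 6.** *Let T be a connected Stein manifold, and let H ⊂ T be a domain from which all holomorphic functions extend to T. If V: T → X is holomorphic, every lift of V|H to Ω extends to a lift of V.*

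*Proof.* The fibre product T ×_X Ω is locally Stein over T. Its components are Stein, by [DG]. The given lift is a section over H with values in one component. Embed that component as a closed submanifold of an affine space and extend the coordinate functions. By the identity theorem, the extension takes values in the component and is a section. ∎

**Lemma 7.** *In (F), suppose that V has compatible lifts to Ω on A × B and on the fibre over b₁. Let Σ′ be a component of Σ that meets the boundary. Then the lift on the collar extends to Σ′ minus the nodes of Σ, and its image is relatively compact in Y.*

*Proof. Smooth fibres.* The singular fibres lie over a discrete set, so its complement B° ⊂ B is connected. Let B′ ⊂ B° be the set of points whose fibre lifts compatibly with the collar. It contains b₁. It is open because fibres are compact and π is a local biholomorphism.

Let b ∈ B° lie in the closure of B′. The interior of the fibre over b has a Stein neighbourhood [S], on which a coordinate vector field of B lifts holomorphically. Its flow gives a product chart E × Δ in 𝒞. Here Δ is a disc about b, and E is the fibre with a thin strip along the boundary removed.

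The lift is already defined on

$$(A'\times\Delta)\cup(E\times\Delta'),$$

where A′ is a collar of ∂E and Δ′ is a disc in Δ ∩ B′. Holomorphic functions extend from this set to E × Δ, by the Cauchy integral on the open Riemann surface E. Lemma 6 gives b ∈ B′. Hence B′ = B°.

*The central fibre.* Shrink B to a disc about b₀ containing no other singular value. Resolve the singularities of 𝒞, which lie at nodes of Σ. Let F be the set of points of the central fibre near which the lift does not extend.

Apply Lemma 6 to the subset (Δ × (Δ∖{0})) ∪ (Δ′ × Δ) of a bidisc. It shows that if the lift extends at one point of a component of the fibre, then it extends at every point of that component where the reduced fibre is smooth. Lemma 6 also removes isolated points. Thus F is a union of components of the fibre. None of them meets the collar.

The central fibre is a connected principal divisor. Write it as D + D′, where D is the part supported on F. Every component Fᵢ of F satisfies D·Fᵢ = −D′·Fᵢ ≤ 0, with strict inequality somewhere on each connected component of F. So F has negative definite intersection matrix. By [Gra], its connected components contract to normal points.

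The lift tends to ∞ on approaching F. Otherwise its values along some sequence xₖ → x ∈ F would converge to a point y ∈ Ω. It would then agree near xₖ with the local lift of V taking x to y. The complement of F in a small ball about x is connected, so the two lifts would agree on that complement. This contradicts x ∈ F.

Lemma 4 now extends the lift continuously across F, with values in Y. The strict transform of Σ′ is compact and meets F only over nodes of Σ. This proves the lemma. ∎

**Proposition 8.** *Every controlled sequence uₙ: Σₙ → Ω has a subsequence whose images lie in a compact subset of Y, and hence of W.*

*Proof.* By disk-convexity and (G), we may assume that vₙ = π∘uₙ converges to v: Σ → X.

Call a component of Σ *visible* if uₙ(κₙ⁻¹(x)) converges in Ω for some non-nodal point x of that component. In that case uₙ∘κₙ⁻¹ converges near x too. Components meeting the boundary are visible.

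Pass to a subsequence with as many visible components as possible. Then no further subsequence converges in Ω at a non-nodal point of any other component.

On each visible component, remove a small coordinate disc on which the maps converge, and remove corresponding discs from the Σₙ. The images of these discs stay in a compact set, and the remaining sequence is still controlled. So we may assume that every visible component meets the boundary.

Apply (F) with a sufficiently small family. The limit of the uₙ on A is a lift of v|A. It extends to a lift of V on A × B, which agrees with uₙ over b₁. By Lemma 7, v has a lift ṽ on the visible components minus the nodes, and the closure Γ of its image in Y is compact. Lifting paths that start in the collar shows that uₙ∘κₙ⁻¹ → ṽ wherever ṽ is defined.

We claim that every accumulation point y ∈ Ω of the sets uₙ(Σₙ) lies in Γ. Suppose that uₙ(zₙ) → y and κₙ(zₙ) → z along a subsequence. Choose a neighbourhood O of y on which π is injective, and a connected neighbourhood G of z with v(G) relatively compact in π(O).

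For large n, the connected set κₙ⁻¹(G) contains zₙ and is mapped by vₙ into π(O). Hence uₙ = (π|O)⁻¹∘vₙ on it. Every non-nodal x ∈ G therefore lies on a visible component, and ṽ(x) = (π|O)⁻¹(v(x)). Letting x → z gives y ∈ Γ.

Finally, choose a relatively compact neighbourhood N of Γ in Y whose boundary contains no puncture. By the claim, uₙ(Σₙ) misses ∂N for large n. It is connected and meets N, so it lies in N. ∎

**Proposition 9.** *The surface W, with its complex structure J₀ and a form σ from Lemma 5, satisfies (C).*

*Proof.* Fix J, β and K. Enlarge K so that J = J₀ outside K, so that K contains a cycle representing β, and so that K contains every R_y it meets. Let Cₙ be connected embedded J-curves of class β meeting K. It suffices to find a subsequence contained in a compact set. The Cₙ have fixed σ-area and, by (J1), fixed genus.

Suppose that R_y is disjoint from K. Its components have intersection number zero with β, and none of them equals Cₙ. By positivity of intersections, Cₙ misses R_y. Thus Cₙ∖K ⊂ Ω.

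The π\*ω-areas of Cₙ∖K are bounded. Indeed, the integral of π\*ω over Cₙ depends only on β, and its integral over Cₙ ∩ K is bounded in absolute value by a constant times the σ-area.

By Bishop's compactness theorem, a subsequence of the Cₙ∖K converges to an analytic curve C_∞ in W∖K. Choose a compact neighbourhood K′ of K whose boundary is smooth, lies in Ω, and meets C_∞ transversally at smooth points.

The circles of C_∞ ∩ ∂K′ have disjoint neighbourhoods A × Δ, relatively compact in Ω∖K, in which C_∞ is A × {0}. Here A is an annulus whose two ends lie on opposite sides of ∂K′. For large n, the curve Cₙ meets ∂K′ only in these boxes. In each box it is a branched covering of A of bounded degree.

Since the genus is bounded, Riemann–Hurwitz bounds the number of branch points. After passing to a subsequence, each A contains a fixed concentric annulus over which no Cₙ is branched. Over that annulus, the components of Cₙ are standard coverings z ↦ zᵏ. After a further subsequence, their parametrizations converge.

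Cut Cₙ along the preimages of the core circles of these smaller annuli. The pieces meeting K stay in the union of K′ and the boxes. The other pieces lie in Ω and have nonempty boundary. Their number, topological types and areas are bounded, and they converge near their boundaries. After passing to a subsequence they form finitely many controlled sequences, and Proposition 8 applies. ∎

## 5. Proofs of the main results

### Proof of Theorem 2

Construct W as in §3, and choose σ equal to π\*ω near M. By Proposition 9 and Theorem 3, W is compact. So there are finitely many curves R_y, and their union is the required R.

We now use the theorem of Liu and Ohta–Ono, in the form [MS1, Corollary 1.5]. It says that a closed symplectic 4-manifold containing an embedded symplectic surface with c₁ > 0, other than an exceptional sphere, is a blow-up of a rational or ruled symplectic manifold.

In particular b₂⁺(W) = 1. Also, for every tame almost complex structure, each point of W lies on a nonconstant holomorphic sphere [M1, We]. So the complex surface W is covered by rational curves. By the classification of compact complex surfaces, it is projective and birationally ruled. ∎

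**Lemma 10.** *Let f: W → X′ be a holomorphic map of compact connected complex surfaces, with b₂⁺(W) = 1. Suppose that f is injective near an embedded oriented surface M with M² > 0. Then f has degree one.*

*Proof.* Let k ≥ 1 be the degree. Put m = [M] and, using Poincaré duality, h = f\*f_\*m. Since f is an orientation-preserving embedding near M, we have (f_\*m)² = m². Hence h·m = m² and h² = km².

The class h − m is therefore orthogonal to m and has square (k − 1)m². Since m² > 0 and b₂⁺(W) = 1, this forces k = 1. ∎

### Proof of Theorem 1

By (1), the hypotheses imply M² > 0. By (J2), we may replace M by a homologous embedded symplectic surface in U.

Let Ω ⊃ U be the envelope of meromorphy of U. Meromorphic functions extend from Hartogs figures by Levi's theorem. Hence Ω is locally Stein, by Oka's theorem (see [DG, KS]).

Theorem 2 gives Ω = W∖R and a holomorphic map π: W → X. Its image is a compact analytic set with nonempty interior, so it is all of X. Thus X is compact.

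The map π is injective on U, so Lemma 10 shows that it is bimeromorphic. Therefore X is projective and birationally ruled.

A meromorphic function on U extends to Ω by definition. It extends across the finitely many normal points of Y∖Ω by Levi's theorem, and so defines a meromorphic function on W. Since π is bimeromorphic, that function descends to X, where it is rational. ∎

### Proof of the Corollary

Embed X′ in projective space and apply Theorem 1 to the affine coordinates of the map. This gives a dominant rational map X ⇢ X′. Its points of indeterminacy lie outside U. Resolve them by blowing up, which preserves b₂⁺ = 1, and apply Lemma 10. ∎

## 6. Examples

**The excluded spheres.** Take the exceptional curve of a blow-up, or a fibre of ℂP¹ × ℂP¹. These are symplectic spheres with c₁ equal to 1 and 2 respectively. They have neighbourhoods that are a blown-up ball and Δ × ℂP¹. Both neighbourhoods carry holomorphic functions that are not rational.

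**The bound c₁(M) > 0 is sharp, even when M² > 0.** Let M be a smooth complex curve of genus g ≥ 2 in a K3 surface. Choose a hyperkähler structure (I,J,K), where I is the given complex structure. For 0 < θ < π/2, let X be the same manifold with complex structure I cos θ + J sin θ and Kähler form ω = ω_I cos θ + ω_J sin θ.

The operator J maps TM to its orthogonal complement. So M is ω-symplectic and totally real in X, with c₁(M) = 0 and M² = 2g − 2 > 0. Being totally real, M has a basis of Stein neighbourhoods. Each of them is its own envelope of meromorphy.

**The completion in §3 is necessary.** Let X be the Hirzebruch surface containing the minimal resolution of ℂ²/±1, and let Z be the exceptional curve. Let q: ℂ²∖{0} → X∖Z be the quotient map. On the disc Δ = {|ζ − 1/2| ≤ 1} put

$$D_t(\zeta)=(\zeta,\ \zeta^2+it),\qquad 0\le t\le2.$$

Let E be the union of D₂(Δ) and all the circles D_t(∂Δ). This is a compact connected set.

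A point of E ∩ (−E) would give ζ with ±ζ ∈ Δ and 2ζ² + i(t + s) = 0, where s,t ∈ [0,2]. If both ±ζ lie on ∂Δ, then 2ζ² = −3/2, so the equation fails. Otherwise t + s ≥ 2 while |2ζ²| ≤ 3/2, so it fails again.

Thus q maps a connected neighbourhood of E biholomorphically onto a domain U ⊂ X. The coordinate z₂ is a function on U. Its square is a rational function on X vanishing to order one along Z. So the envelope of meromorphy of U has no point over Z.

By Lemma 6, the discs q∘D_t lift to this envelope for all t > 0. Their areas are bounded, since they are parts of algebraic curves of bounded degree. As t → 0 they converge near the boundary, but q(D_t(0)) tends to a point of Z. The envelope is therefore not disk-convex, although X is compact.
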